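# A Peierls argument with the optimal dependence on the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ordinary Peierls argument for the $D$-dimensional Ising model needs $\beta J$ to be at least of order $\log D/D$, although the transition occurs at order $1/D$. We remove the logarithm by constructing a family of approximate contours with only $e^{O(n/D)}$ members of area $n$. The resulting argument uses neither reflection positivity nor correlation inequalities. It proves spontaneous magnetization at temperatures up to order $JD$, in the simultaneous presence of frustrating perturbations, random bonds of width up to order $J\sqrt D$ and, for $D\ge3$, random fields of width up to order $JD$. All three orders are optimal. In particular, the bias needed to make the $\pm J$ spin glass ferromagnetic is of order $D^{-1/2}$.

## 1. Peierls contours and the Ising model in high dimension

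Among the methods that establish long range order, the Peierls argument [1] stands out for its robustness. It only compares the energy of an interface with its entropy, so it survives frustration and disorder. Its weakness is quantitative, and grows with the dimension.

Let $\Lambda\subset\mathbb Z^D$, $D\ge2$, be a rectangular box with $N$ sites. The spins are $\sigma_x=\pm1$, with $\sigma_x=+1$ outside $\Lambda$. For a nearest neighbour bond $e=xy$ put $\sigma_e=\sigma_x\sigma_y$. We consider the energy

$$H_\omega(\sigma)=-\sum_{e\cap\Lambda\neq\emptyset}(J+g_e)\sigma_e-\sum_{x\in\Lambda}h_x\sigma_x+\Phi(\sigma),\qquad J>0. \tag{1}$$

The disorder $\omega=(g,h)$ consists of independent symmetric random variables with

$$\mathbb E e^{\lambda g_e}\le e^{\lambda^2v^2/2},\qquad \mathbb E e^{\lambda h_x}\le e^{\lambda^2w^2/2}\qquad(\lambda\in\mathbb R).$$

If $D=2$ we require $w=0$.

For a finite set $F$, let $\partial F$ be the set of bonds with exactly one endpoint in $F$, and let $\sigma^F$ be $\sigma$ reversed on $F$. The non-random perturbation $\Phi$ is only assumed to satisfy

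$$|\Phi(\sigma^F)-\Phi(\sigma)|\le J|\partial F|\qquad(F\subset\Lambda). \tag{2}$$

This covers any sum of flip-invariant terms $\Phi_X$, supported on connected sets $X$, with $\sum_{X\supset e}\|\Phi_X\|_\infty\le J/2$ for every bond $e$. The usual ferromagnet is the case $v=w=\Phi=0$.

Write $\langle\cdot\rangle$ for the Gibbs average at inverse temperature $\beta$, and $N_-$ for the number of minus spins. The mean magnetization is $1-2\,\mathbb E\langle N_-\rangle/N$, so we need an upper bound on $\mathbb E\langle N_-\rangle/N$ that is uniform in $\Lambda$.

For the usual ferromagnet, Bonati [2] derived such a bound in every dimension. It requires $9e^{-4\beta J}<1$, however large $D$ is. Lebowitz and Mazel [3] showed that the number of contours of area $n$ grows like $D^{\Theta(n/D)}$, and Balister and Bollobás [4] sharpened the constants. Ordinary contours therefore work down to $\beta J\asymp\log D/D$ and no further. This obstruction is real, since the minority spins percolate in part of the ordered phase [5]. The true threshold $\beta_cJ\sim1/(2D)$ is known by other means, notably the infrared bound [6, 7], but those methods do not apply to Eq. (1) in general.

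With disorder less is known. For Gaussian or $\pm J$ bonds, a union bound over ordinary contours, as in the quenched arguments of [8], needs $J/v$ to be at least of order $\sqrt{\log D/D}$. The path method of [9] gives order on the Nishimori line, that is, at one temperature for each disorder strength. For random fields, order is known at sufficiently small $w$ in each dimension $D\ge3$ [10, 11].

The purpose of this paper is to obtain the correct dependence on $D$ in all these parameters at once. Throughout, $C$ and $c$ are positive absolute constants, independent of $D$, which may change from line to line. With the convention $1/0=\infty$, set

$$\kappa=\min\Big\{\beta JD,\ \frac{J^2D}{v^2},\ \frac{J^2D^2}{w^2}\Big\}.$$

**Theorem 1.** *For every $D\ge 2$ and every box $\Lambda$,*

$$\mathbb E\langle N_-\rangle\le Ce^{-c\kappa}N. \tag{3}$$

*If $\Phi=0$ and $g_e,h_x$ are Gaussian with variances $v^2,w^2$, then also $\mathbb E\langle N_-\rangle\ge ce^{-C\kappa}N$.*

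*Eq. (3) holds as well for the $\pm J$ model, in which $\Phi=0$ and the couplings are independent $\pm1$ variables of mean $b>0$. In that case $\kappa$ is computed with $J=b$ and $v=1$.*

The bounds are proved site by site, and letting $\beta\to\infty$ extends them to ground states. They rest on the following combinatorial statement.

**Theorem 2.** *For every $D\ge2$ there is a family $\mathcal F$ of finite subsets of $\mathbb Z^D$, each containing the origin, with these properties.*

*(a) If $0\in M\subset\Lambda$ for a box $\Lambda$, then some $F\in\mathcal F$ satisfies $F\subset\Lambda$ and $|\partial F\setminus\partial M|\le|\partial F|/10$.*

*(b) For every integer $s\ge1$, the set $\mathcal F_s=\{F\in\mathcal F:|\partial F|\le2Ds\}$ has at most $e^{Cs}$ elements.*

The closest earlier count is that of Feldheim and Spinka [12], who found entropy $\Theta(n/D)$ for contours obeying a parity constraint. Ising contours obey no such constraint. Like them, we follow Sapozhenko's strategy [13] of approximating first and completing afterwards.

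We construct $\mathcal F$ in Section 2 and count it in Section 3. We then apply it to the model without disorder, to the disordered model, and finally to the $\pm J$ model.

## 2. The geometric problem

Distances are graph distances. A set is *$r$-connected* if any two of its sites can be joined inside it by jumps of length at most $r$. We write $\triangle$ for symmetric difference, so that $\partial(A\triangle B)=\partial A\triangle\partial B$. For a finite set $A$:

- $n_A(x)$ is the number of neighbours of $x$ in $A$;
- $d_A(x)$ is the number of bonds of $\partial A$ at $x$, so that $\sum_xd_A(x)=2|\partial A|$;
- $V(A)=\{x:d_A(x)>0\}$.

We use the standard consequence of the Loomis–Whitney inequality [14],

$$|\partial A|\ge2D|A|^{1-1/D}. \tag{4}$$

We also need the local inequality

$$\sum_{y\sim x}d_A(y)\ge d_A(x)\,\big(2D-d_A(x)\big). \tag{5}$$

Its right side counts the pairs $(y,z)$ of neighbours of $x$ with $xy\in\partial A$ and $xz\notin\partial A$. If $y$ and $z$ are opposite neighbours, assign the bond $xy$ to the pair. Otherwise exactly one of the two bonds joining $y$ and $z$ to $y+z-x$ lies in $\partial A$, and we assign that bond. Different pairs receive different bonds, all counted on the left side. This proves Eq. (5).

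Call $A$ *stable* if $d_A\le3D/2$ everywhere. Let $P$ be the operator that averages a function over the $2D$ neighbours of a site. For stable $A$, Eq. (5) gives

$$Pd_A\ge d_A/4. \tag{6}$$

Call $U$ *sparse* if $n_U<D/40$ everywhere. A *group* is a set of at least $D/40$ neighbours of one site, its *centre*. By removing groups for as long as possible, we can split any finite set $W$ into a sparse set and at most $40|W|/D$ disjoint groups.

Given $0\in M\subset\Lambda$, we proceed as follows.

1. Choose a finite set $A^*$ minimizing $|\partial A^*|+D|A^*\triangle M|$. This is a lattice form of a functional used in image denoising [15].
2. Put $W=A^*\triangle M$. Split $W\setminus\{0\}$ into groups and a sparse set $U$, and put $R^*=W\setminus U$.
3. Decompose $V(A^*)\cup R^*$ into its 2-connected components $\Gamma$.

Thus we smooth $M$, and then undo the smoothing at the origin and wherever the changes are dense.

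Adding or removing a site $x$ changes $|\partial A^*|$ by $2D-2d_{A^*}(x)$ and the penalty by at most $D$. Hence $A^*$ is stable. Intersecting a set with a box does not increase its number of boundary bonds on any lattice line, so minimality also gives $A^*\subset\Lambda$.

Fix a component $\Gamma$. The bonds of $\partial A^*$ in any elementary square have all their endpoints in a single component. So the bonds of $\partial A^*$ with endpoints in $\Gamma$ meet every square, and hence every closed path, an even number of times. Since $\Lambda^c$ is connected, they form the boundary of a unique set $A_\Gamma\subset\Lambda$. Define

$$R_\Gamma=R^*\cap\Gamma,\qquad F_\Gamma=A_\Gamma\triangle R_\Gamma .$$

A finite set is determined by its boundary, so the symmetric difference of all the $A_\Gamma$ is $A^*$. That of all the $F_\Gamma$ is therefore $A^*\triangle R^*=M\triangle U$, which contains the origin. We select a component with $0\in F_\Gamma$ and drop the subscript $\Gamma$. The following facts hold.

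- **(P1)** $0\in F=A\triangle R\subset\Lambda$. The set $A$ is stable, $\Gamma=V(A)\cup R$ is 2-connected, and $R\setminus\{0\}$ is a disjoint union of groups.
- **(P2)** $|\partial A|+D|R|\le|\partial F|$.
- **(P3)** $|\partial F\setminus\partial M|\le|\partial F|/10$.

For (P1), note that $d_A=d_{A^*}1_\Gamma$, and that each group has diameter at most 2 and so lies in one component.

For (P2), compare $A^*$ with $A^*\triangle R$. Since $R\subset W$, minimality gives

$$|\partial(A^*\triangle R)|\ge|\partial A^*|+D|R|.$$

Every bond of $\partial F$ has an endpoint in $\Gamma$, while no bond of $\partial A^*\setminus\partial A$ does. So $\partial(A^*\triangle R)$ is the disjoint union of these two sets, and (P2) follows.

For (P3), the sets $\partial F_\Gamma$ of different components are disjoint, so

$$\partial F\subset\partial(M\triangle U)=\partial M\triangle\partial U.$$

A bond of $\partial F\setminus\partial M$ therefore has an endpoint in $U$, and it lies in $\partial R$ or in $\partial A$. At most $D|R|/40$ bonds join $R$ to the sparse set $U$. By Eq. (6), the number of bonds of $\partial A$ touching $U$ is at most

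$$\sum_{x\in U}d_A(x)\le4\sum_{x\in U}Pd_A(x)=\frac2D\sum_yd_A(y)\,n_U(y)\le\frac{|\partial A|}{10}.$$

Together with (P2), this proves (P3).

Let $\mathcal F$ consist of all sets $F$ obtained in this way from some finite $M\ni0$. This establishes Theorem 2(a). For each $F\in\mathcal F$ we fix one pair $(A,R)$ that produces it.

## 3. The counting problem

Let $F\in\mathcal F_s$ with $F\ne\{0\}$. By (P2),

$$\sum_xd_A(x)\le4Ds,\qquad|R|\le2s,$$

and $R\setminus\{0\}$ consists of at most $80s/D$ groups.

The steps of a closed lattice walk can be matched in opposite pairs. With the Cauchy–Schwarz inequality, this gives

$$P^{2t}(x,z)\le P^{2t}(0,0)\le(2t-1)!!\,(2D)^{-t}. \tag{7}$$

By Eq. (6), $P^4d_A\ge1/256$ on $V(A)$. Hence

$$\sum_{z:\,|z-x|\le4}d_A(z)\ge D^2/192\qquad(x\in V(A)). \tag{8}$$

Either $A\neq\emptyset$ or $R$ contains a group, and in both cases $s\ge D/768$.

Call a choice *cheap* if it has at most $\exp(Cs\log D/D)$ outcomes. A set of at most $L$ elements has at most $(eL/k)^k$ subsets of size at most $k$, for $0<k\le L$. So choosing at most $Cs/D$ sites from a known set of at most $CsD^{23}$ sites is cheap. We now specify $F$ in four stages.

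**A skeleton.** If $0\notin R$, then $0\in A$, and $|A|\le s^2$ by Eq. (4). In either case $\Gamma$ contains a site $(k,0,\dots,0)$ with $0\le k<s^2$. We call it the *anchor*. Choosing it is cheap because $s\ge D/768$.

Let $T$ be a maximal subset of $\Gamma$ that contains the anchor and has mutual distances at least 9. Every site of $\Gamma$ is within distance 8 of $T$, so $T$ is 18-connected.

The balls of radius 4 about the sites of $T$ are disjoint, so Eq. (8) gives $|T\cap V(A)|\le768s/D$. Also, $T$ has at most one site in each group. Thus $|T|\le Cs/D$. A walk around a spanning tree lists $T$ in at most $Cs/D$ jumps, each with at most $(2D+1)^{18}$ possibilities. Choosing $T$ is therefore cheap.

**The set $A$ away from the skeleton.** Let $B_0\supset\Gamma$ be the set of sites within distance 8 of $T$, so that $|B_0|\le CsD^7$. Each connected component of $B_0^c$ lies entirely inside or entirely outside $A$, and the infinite one lies outside.

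The boundaries of the finite components $K$ are disjoint subsets of $\partial B_0$. By Eq. (4), $|\partial K|\ge D\min(|K|,2^D)$. Hence

$$\sum_K\min(|K|,2^D)\le2|B_0|.$$

Let $B$ be the union of $B_0$ with the components having fewer than $2^D$ sites. This set is determined by $T$, and $|B|\le CsD^7$. At most $CsD^72^{-D}\le Cs/D$ finite components remain. One bit for each of them specifies $A\setminus B$, which is cheap.

**An approximation of $A$.** We use random sampling, in the spirit of Maurey's empirical method [16]. Let $S$ contain each site of $A\cap B$ independently with probability $D^{-8}$, and put

$$f=P^{15}\big(1_{A\setminus B}+D^81_S\big),\qquad A'=\{x:f(x)\ge1/2\}.$$

The mean of $|S|$ is at most $Cs/D$, and the mean of $f$ is $P^{15}1_A$. By independence and Eq. (7), the mean of $\|f-P^{15}1_A\|_2^2$ is at most

$$|B|\,D^8P^{30}(0,0)\le Cs.$$

Markov's inequality lets us fix $S$ with $|S|\le Cs/D$ and $\|f-P^{15}1_A\|_2^2\le Cs$. Choosing $S\subset B$ is cheap.

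Since $P$ is a contraction in $\ell^1$,

$$\|P^{15}1_A-1_A\|_1\le15\,\|P1_A-1_A\|_1=\frac{15}{2D}\sum_xd_A(x)\le30s.$$

At a site of $A\triangle A'$, either $|f-P^{15}1_A|\ge1/4$ or $|P^{15}1_A-1_A|\ge1/4$. We have thus shown that

$$|A\triangle A'|\le Cs,\qquad A'\text{ belongs to a list of at most }e^{Cs\log D/D}\text{ sets}, \tag{9}$$

where the list depends only on $s$ and $D$. Moreover $f=1_A$ at distance greater than 15 from $B$, so $A\triangle A'$ lies within distance 15 of $B$.

**Completion.** Split $A\triangle A'$ into a sparse set and at most $Cs/D$ groups. The centres lie within distance 16 of $B$, so choosing them is cheap. Given the centres, the union of the groups has at most $2^{2D\cdot Cs/D}\le e^{Cs}$ possibilities. Correcting $A'$ on this union gives a set $A''$ with $A\triangle A''$ sparse. In particular $|n_A-n_{A''}|<D/40$.

Stability says that $n_A\ge D/2$ on $A$ and $n_A\le3D/2$ off $A$. Therefore $n_{A''}(x)<D/4$ forces $x\notin A$, and $n_{A''}(x)>7D/4$ forces $x\in A$. Every other site has $d_A(x)\ge D/5$, so there are at most $20s$ of them. They are identified by $A''$, and one bit for each determines $A$.

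Finally, the at most $80s/D$ centres of the groups in $R$ lie within distance 9 of $T$. So $R$ also has at most $e^{Cs}$ possibilities, including one bit for the origin. Multiplying the counts of the four stages proves Theorem 2(b). ∎

## 4. The problem without disorder

After a translation, it suffices to bound the probability that $\sigma_0=-1$, for any box containing the origin. We may assume that $\kappa$ exceeds a large absolute constant, since otherwise Eq. (3) is trivial.

From now on, $F$ ranges over the members of $\mathcal F$ contained in $\Lambda$. The *size* of $F$ is $s=\lceil|\partial F|/2D\rceil$. Since $|\partial F|\ge2D$, a set of size $s$ has $|\partial F|\ge Ds$.

Suppose that $\sigma_0=-1$, and apply Theorem 2(a) to the set $M$ of minus spins. At least nine tenths of the bonds of $\partial F$ have $\sigma_e=-1$. By Eq. (2),

$$2J\sum_{e\in\partial F}\sigma_e+\Phi(\sigma^F)-\Phi(\sigma)\le-\tfrac35J|\partial F|. \tag{10}$$

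When $g=h=0$, the left side is the change of energy under the bijection $\sigma\mapsto\sigma^F$. For a fixed $F$, the configurations satisfying Eq. (10) thus have probability at most $e^{-3\beta J|\partial F|/5}$. Theorem 2(b) now gives

$$\frac{\langle N_-\rangle}{N}\le\sum_{s\ge1}e^{Cs}e^{-3\beta JDs/5}\le Ce^{-c\beta JD},$$

which is Eq. (3) in this case.

## 5. The disordered problem

Following Ding and Zhuang [11], we reverse the disorder together with the spins. Let $\omega^F=(g^F,h^F)$ be obtained by changing the sign of $g$ on $\partial F$ and of $h$ on $F$. Then $H_{\omega^F}(\sigma^F)-H_\omega(\sigma)$ is again the left side of Eq. (10). Hence $\sigma_0=-1$ implies that, for some $F$, the configuration belongs to

$$\mathcal E_F=\big\{\sigma:\ H_{\omega^F}(\sigma^F)\le H_\omega(\sigma)-\tfrac15J|\partial F|\big\}.$$

To obtain Eq. (3), it is enough to prove that

$$\mathbb E\big\langle 1_{\bigcup_F\mathcal E_F}\big\rangle\le Ce^{-c\kappa}. \tag{11}$$

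Let $\psi=\beta^{-1}\log Z$, where $Z$ is the partition function, and define

$$X_F=\psi(g^F,h^F)-\psi(g,h^F),\qquad Y_F=\psi(g,h^F)-\psi(g,h).$$

Summing over the reversed configurations gives

$$\langle1_{\mathcal E_F}\rangle\le\exp\big[-\beta\big(\tfrac15J|\partial F|-X_F-Y_F\big)\big].$$

If $X_F,Y_F\le J|\partial F|/20$ for all $F$, these probabilities add up to at most $\sum_se^{Cs-\kappa s/10}\le Ce^{-c\kappa}$. It remains to bound the probability that this condition on the disorder fails.

We use a standard martingale estimate [17]. Suppose that $\mathbb Ee^{\lambda\xi}\le e^{\lambda^2v^2/2}$ for all $\lambda$, that $\xi'$ is an independent copy of $\xi$, and that $\phi$ is 2-Lipschitz. Jensen's inequality and the exchange of $\xi$ and $\xi'$ give

$$\mathbb Ee^{\lambda(\phi(\xi)-\mathbb E\phi(\xi))}\le\mathbb E\cosh\big(\lambda(\phi(\xi)-\phi(\xi'))\big)\le\mathbb E\cosh\big(2\lambda(\xi-\xi')\big)\le e^{4\lambda^2v^2}.$$

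By successive conditioning, a centred function of $n$ such independent variables, 2-Lipschitz in each, obeys the bound $e^{4\lambda^2v^2n}$.

Now $\psi$ is 1-Lipschitz in each $g_e$ and each $h_x$. Conditionally on all variables except $g_e$, $e\in\partial F$, the quantity $X_F$ is odd, and hence centred. Likewise $Y_F-Y_{F'}$ is odd in the variables $h_x$, $x\in F\triangle F'$. Therefore

$$\mathbb Ee^{\lambda X_F}\le e^{4\lambda^2v^2|\partial F|},\qquad\mathbb Ee^{\lambda(Y_F-Y_{F'})}\le e^{4\lambda^2w^2|F\triangle F'|}. \tag{12}$$

For the bonds, a union bound suffices:

$$\mathbb P\big(X_F>J|\partial F|/20\text{ for some }F\big)\le\sum_{s\ge1}e^{Cs}e^{-cJ^2Ds/v^2}\le Ce^{-c\kappa}.$$

For the fields we may assume $D\ge3$, and we use a multiscale bound as in [18]. Give $\mathcal F_s\cup\{\emptyset\}$ the metric $|F\triangle F'|^{1/2}$. By Eq. (4), $|F|\le s^{D/(D-1)}$, so the diameter is at most $2s^{3/4}$. Let $\mathcal N(r)$ be the least number of finite sets needed to approximate every member up to $r$ sites. Appendix A shows that

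$$I=\int_0^\infty\sqrt{\log\mathcal N(\rho^2)}\,d\rho\le Cs. \tag{13}$$

Dudley's inequality [19, Theorem 8.1.6] applies to the increments in Eq. (12), with $Y_\emptyset=0$. It states that, with probability at least $1-2e^{-u^2}$, every $Y_F$ with $F\in\mathcal F_s$ is at most $Cw(I+u\cdot\mathrm{diameter})$.

Take $u=c\sqrt\kappa\,s^{1/4}$ with $c$ small. Since $w\le JD/\sqrt\kappa$ and $\kappa$ is large, this bound is at most $JDs/20$. Thus

$$\mathbb P\big(Y_F>J|\partial F|/20\text{ for some }F\big)\le\sum_{s\ge1}2e^{-c\kappa\sqrt s}\le Ce^{-c\kappa}.$$

This proves Eq. (11), and with it Eq. (3). ∎

## 6. The $\pm J$ problem

The couplings $J_e=\pm1$ are not symmetric about their mean $b$, so one more step is needed. Write

$$J_e=a_e+g_e,\qquad g_e=(1-a_e)\varepsilon_e,$$

where the $a_e$ are Bernoulli variables of mean $b$ and the $\varepsilon_e$ are uniform signs, all independent.

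The proof of Eq. (11) never used the value of the non-random part of the couplings. It therefore applies conditionally on $a$, with $J=b$ and $v=1$. The events become

$$\mathcal E_F=\Big\{-\sum_{e\in\partial F}a_e\sigma_e\ge b|\partial F|/10\Big\}.$$

We must show that, outside an event of small probability, $\sigma_0=-1$ implies one of them.

Note that $\kappa\le b^2D\le bD\le D$. By Hoeffding's inequality, every $F$ has $J_e=+1$ on at least two fifths of $\partial F$, except with probability at most $\sum_se^{Cs-Ds/50}\le Ce^{-c\kappa}$. Condition on couplings with this property, on $h$, and on a configuration with $\sigma_0=-1$. Let $F$ be given by Theorem 2(a), and put $n=|\partial F|$.

The Gibbs measure depends on $a$ only through the couplings. So the $a_e$ are still conditionally independent. They vanish where $J_e=-1$, and elsewhere they have mean $q=2b/(1+b)\ge b$.

Among the positive bonds of $\partial F$, at most $n/10$ have $\sigma_e=+1$ and at least $3n/10$ have $\sigma_e=-1$. Hence $-\sum_{\partial F}a_e\sigma_e$ has conditional mean at least $qn/5$ and variance at most $qn$. By Bernstein's inequality, it is smaller than $qn/10$ with probability at most $e^{-cqn}\le e^{-cbD}\le e^{-c\kappa}$. This proves Eq. (3) for the $\pm J$ model. ∎

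The lower bound in Theorem 1 is proved in Appendix B.

## 7. Conclusions

Allowing one tenth of a contour to be misplaced lowers the entropy per bond from order $\log D/D$ to $O(1/D)$, and leaves a fixed fraction of the energy gain intact. There is no conflict with the obstruction described in [3, 5]. The set $F$ need not enclose the minus cluster of the origin, so the minority spins are free to percolate.

Theorem 1 gives mean magnetization at least $1/2$, uniformly in the volume, whenever

$$\beta J\ge C/D,\qquad v\le cJ\sqrt D,\qquad w\le cJD.$$

Its lower bound shows that none of these conditions can be relaxed by more than a constant factor. To our knowledge, order at the last two scales had not been established for the nearest neighbour model, apart from what path methods give on the Nishimori line.

For the $\pm J$ model in zero field, the order of the threshold itself is now determined. Nishimori's inequality [20] states that $(\mathbb E\langle\sigma_0\rangle_\beta)^2\le\mathbb E\langle\sigma_0\rangle_{\beta_N}^2$, where $\tanh\beta_N=b$. By [21], the right side is at most the probability that the origin is joined to $\Lambda^c$ in bond percolation of parameter $b^2$. So if $b^2<1/(2D-1)$, the mean magnetization vanishes in the thermodynamic limit at every temperature. Theorem 1 supplies the converse: if $b\ge C/\sqrt D$, the model is magnetized for all $\beta\ge C/(bD)$, including zero temperature.

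Our constants are large. For the unperturbed ferromagnet we do not improve the numerical bounds on $\beta_c$ given by reflection positivity [6], such as Qiu's $\beta_cJ<0.2294$ in $D=3$ [22]. The gain is the removal of the logarithm from the contour method, which carries the optimal scales over to models that lack that symmetry.

## Appendix A. The integral in Eq. (13)

Substitute $\rho^2=\ell s$. The empty set approximates every member once $\ell\ge\ell_*=s^{1/(D-1)}$, so

$$I=\frac{\sqrt s}{2}\int_0^{\ell_*}\sqrt{\frac{\log\mathcal N(\ell s)}{\ell}}\;d\ell .$$

Let $j=\min(D,5)$, and let $C_0\ge60$ be a large absolute constant. We claim that

$$\log\mathcal N(\ell s)\le\begin{cases}Cs,&\ell>0,\\ Cs\log D/D,&\ell\ge C_0,\\ CsD\,\ell^{1-j}\log\ell,&\max(C_0,\sqrt D)\le\ell\le\ell_*.\end{cases}$$

The first line is Theorem 2(b). The second follows from Eq. (9) and $|R|\le2s$. When $s<D/768$, only $\{0\}$ and $\emptyset$ occur, and $\mathcal N(\ell s)=1$ for $\ell\ge1$.

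For the third line, fix $F\in\mathcal F_s$. Choose the $j$ directions carrying the fewest bonds of $\partial F$, and label them $1,\dots,j$. Together they carry at most $10s$ bonds.

Put $L=\lfloor\ell/30\rfloor$, and let $\theta_2,\dots,\theta_j$ be independent and uniform modulo $L$. Let $\pi(x)$ be obtained by rounding $x_i$ down to $\theta_i+L\mathbb Z$ for $2\le i\le j$, and set $F'=\{x:\pi(x)\in F\}$.

Translating $F$ by one step changes as many sites as $\partial F$ has bonds in that direction. The vector $x-\pi(x)$ is uniform on $\{0,\dots,L-1\}^{j-1}$. Hence $|F\triangle F'|$ has mean at most $10Ls$.

Given the directions and $\theta$, the set $F'$ is determined by the bonds of $\partial F$ lying on those lines in direction 1 that $\pi$ fixes. Their number has mean at most $10sL^{1-j}$. So for some $\theta$ we have $|F\triangle F'|\le\ell s$, and there are at most $m=\lceil30sL^{1-j}\rceil$ such bonds. Put $y=s\ell^{1-j}$. Since $\ell\le\ell_*$, we have $1\le y\le m\le Cy$.

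Each of these bonds touches $\Gamma$, which is 2-connected and has at most $4Ds$ sites. List their lower endpoints in the order of a walk around a spanning tree of $\Gamma$, starting from the anchor. If the list is not empty, pad it to length $m$ by repeating its last entry. The increments form a vector in $\mathbb Z^{mD}$ of $\ell^1$ norm at most $CDs$. The number of such vectors is at most

$$\big(2e(1+Cs/m)\big)^{mD}\le\exp(CDy\log\ell).$$

Because $D\le\ell^2\le s$, the directions, the shift and the anchor have at most $s^C$ possibilities. This factor is absorbed, since $\log s=\log y+(j-1)\log\ell\le Cy\log\ell$. The claim follows.

Inserting the three bounds gives

$$\frac Is\le C+CD^{1/4}\sqrt{\frac{\log D}{D}}+C\sqrt D\int_{\sqrt D}^\infty\ell^{-j/2}\sqrt{\log\ell}\;d\ell .$$

The last term is finite for $D=3,4$, and is at most $CD^{-1/4}\sqrt{\log D}$ for $D\ge5$. This proves Eq. (13).

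## Appendix B. The lower bound in Theorem 1

Fix $x\in\Lambda$. Let $p$ be the Gibbs probability that $\sigma_x=-1$, and let $Q(t)$ be the upper tail of the standard Gaussian.

Reversing $h_x$ and the $2D$ full couplings at $x$ turns $p$ into $1-p$. Let $\nu$ and $\tilde\nu$ be the densities of these couplings before and after the reversal. If $v>0$, then

$$2\,\mathbb Ep\ge\int\min(\nu,\tilde\nu)=2Q\big(J\sqrt{2D}/v\big).$$

Next, let $r$ be the value that $p/(1-p)$ takes when $h_x$, and the constant $J$ on the bonds at $x$, are set to zero. Then

$$\frac p{1-p}\ge e^{-2\beta(h_x+2DJ)}\,r.$$

Reversing the variables $g_e$ at $x$ inverts $r$. So $r\ge1$ with probability at least $1/2$, independently of $h_x$. Restricting to $h_x\le0$, and then to $h_x\le-2DJ$, gives

$$\mathbb Ep\ge\tfrac18e^{-4\beta JD},\qquad\mathbb Ep\ge\tfrac14Q(2DJ/w).$$

Since $Q(t)\ge ce^{-t^2}$, the largest of these three lower bounds is at least $ce^{-C\kappa}$. ∎
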